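\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\phi}{\varphi}

\title{Fefferman's stability inequality and the ionization equilibrium of spinless hydrogen}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The rigorous theory of atom formation in the quantum electron-proton gas rests on a hypothesis made by Fefferman in 1985: apart from the hydrogen atom, a system of $n\geq1$ particles has energy at least $-B(n-1)$, with $B$ smaller than the binding energy of hydrogen. We prove this inequality for spinless particles and every mass ratio, including the physical one and the case of fixed protons. The existence of an atomic phase and Saha's law of thermal ionization follow for this model without any hypothesis. The case of electrons with two spin states remains open.
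\end{abstract}

\section{Introduction}

How does the ionization of an atom depend on the temperature? Dolbeault, Felmer and Lewin \cite{DFL} end their study of the Hartree-Fock model with this question. They point out that the free energy of an atom in $\R^3$ is unbounded from below for the Fermi-Dirac entropy, and they work with other entropies for that reason. To keep the physical entropy, one has to consider a gas of positive density. The expected answer is then \emph{Saha's law}, which gives the fraction of ionized atoms in terms of the density and the temperature. We address this form of the question, for the full many-body Coulomb Hamiltonian.

The pressure of the electron-proton gas exists by the work of Lieb and Lebowitz \cite{LL}. Fefferman \cite{Fe} showed that in a suitable regime of low temperature and low density the system is a gas of hydrogen atoms. His result was extended by Conlon, Lieb and Yau \cite{CLY}, by Macris and Martin \cite{MM}, who obtained Saha's law, and by Graf and Schenker \cite{GS}. In all these works, the conclusion that \emph{hydrogen atoms} form is conditional. Let $E(N,M)$ be the ground state energy of $N$ electrons and $M$ protons, and $E_H=E(1,1)$. One assumes that
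\begin{equation}\label{F}
\exists\,B<|E_H|:\qquad E(N,M)\geq -B\,(N+M-1)\quad\text{for all }(N,M)\neq(0,0),\,(1,1).
\end{equation}
We refer to \cite{BM,BaM,Le} for the status of this conjecture.

Inequality \eqref{F} is a form of the \emph{stability of matter} \cite{DL,LT,LS} in which the value of the constant is the whole issue. For large neutral systems it requires a lower bound within a factor two of the energy of separated atoms. The term $-1$ makes it more demanding for small systems. Infinitely heavy protons are the hardest case, in the sense that all other mass ratios follow from it.

We prove \eqref{F} for spinless particles. The proof uses two recent results: the Lieb-Thirring constant of Read and Schulz \cite{RS} and the Lieb-Oxford constant of P\'alsson \cite{Pa}. Inserting these constants in the usual Thomas-Fermi argument is not enough (Remark~\ref{rem:TF}), because that argument overestimates the binding close to the protons. We therefore prove a kinetic energy inequality which cancels the Coulomb singularities exactly, and which keeps the full Lieb-Thirring constant outside small balls. A proton with a close neighbor only gets a small ball, and this loss is paid for by the electrostatic repulsion.

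Several ideas are borrowed. Correcting Thomas-Fermi theory at the nuclei by a gradient term is classical, and so is the reduction to single atoms by Teller's theorem; see \cite{Li}. Our electrostatic estimate is a screened version of the Voronoi cell inequalities of Baxter \cite{Ba} and of Lieb and Yau \cite{LY}. A similar decomposition of the field energy is used in \cite{Pa}.

Section~\ref{sec:results} contains the statements and the deduction of \eqref{F} and of Saha's law from two estimates for fixed protons. These estimates are established in Section~\ref{sec:proofs}.

\section{Results}\label{sec:results}

\subsection{Definition of the Hamiltonian}

We take $\hbar$ and the elementary charge equal to one. For electrons at $x_1,\dots,x_N$ and protons at $R_1,\dots,R_M$, let
$$V(x)=\sum_{j}\frac1{|x-R_j|},\qquad U=\sum_{j<k}\frac1{|R_j-R_k|},\qquad V_C=-\sum_iV(x_i)+\sum_{i<l}\frac1{|x_i-x_l|}+U.$$
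With $T_e=-\frac12\sum_i\Delta_{x_i}$ and $T_p=-\frac12\sum_j\Delta_{R_j}$, the Hamiltonian is
$$H_{N,M}=\frac{T_e}{m_e}+\frac{T_p}{m_p}+V_C .$$
Unless stated otherwise, it acts on scalar wave functions which are antisymmetric in the $x_i$ and in the $R_j$, and $E(N,M)$ is the bottom of its spectrum. Thus $E_H=-m/2$, where $m=m_em_p/(m_e+m_p)$.

We use the following two inequalities. Both constants are taken from preprints of 2026.
\begin{description}
\item[(LT)] For every operator $0\leq\gamma\leq1$ on $L^2(\R^3)$ with density $\rho_\gamma$,
$$\tfrac12\tr(-\Delta\gamma)\geq c\int_{\R^3}\rho_\gamma^{5/3},\qquad c:=4.141 .$$
This is the dual form of the bound $L_{1,3}\leq(2/\sqrt3)L_{1,3}^{\rm cl}$ of \cite[Theorem 2]{RS}, which gives the constant $\frac3{10}(6\pi^2)^{2/3}(3/4)^{1/3}=4.14103\ldots$ With $q$ spin states, $c$ becomes $c\,q^{-2/3}$.
\item[(LO)] For every state of $N$ particles with density $\rho$,
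$$\Big\langle\sum_{i<l}\frac1{|x_i-x_l|}\Big\rangle\geq\frac12D(\rho,\rho)-C\int_{\R^3}\rho^{4/3},\qquad C:=1.451,$$
where $D(\rho,\rho)=\iint\rho(x)\rho(y)|x-y|^{-1}dx\,dy$. This is the inequality of Lieb and Oxford \cite{LO}, proved in \cite[Theorem 1]{Pa} with the constant $\frac9{10}(4\pi/3)^{1/3}=1.45079\ldots$
\end{description}

\subsection{The case of fixed protons}

In this subsection the $R_j$ are arbitrary distinct points, and $T_e+V_C$ acts on the electrons only. The main estimate is the following.

\begin{theorem}[Stability with an explicit constant]\label{thm:static}
For electrons with $q$ spin states, all $N,M\geq1$ and all positions of the protons,
$$T_e+V_C\geq-\,q^{2/3}\,\big(0.499\,N+0.33\,M\big).$$
\end{theorem}

What matters is that $0.499<1/2$ and $0.33<1/3$. For $q=1$, this leaves only the systems with one or two protons.

\begin{proposition}\label{prop:small}
Let $q=1$, $M\in\{1,2\}$ and $N+M\geq3$. Then $T_e+V_C\geq-0.499\,(N+M-1)$.
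\end{proposition}

\begin{remark}\label{rem:TF}
A direct use of (LT) and (LO) bounds the energy from below by
$$c\int\rho^{5/3}-C\int\rho^{4/3}-\int V\rho+\tfrac12D(\rho,\rho)+U.$$
Take three distant protons, each with an exponential density of mass $2/3$ and optimal width. This functional is then close to $-2.10$, whereas \eqref{F} requires a bound above $-2$ for $(N,M)=(2,3)$.
\end{remark}

\subsection{Fefferman's inequality}

\begin{theorem}[Fefferman's inequality]\label{thm:F}
For all masses $m_e,m_p>0$ and all $(N,M)\neq(0,0),(1,1)$,
$$E(N,M)\geq-\,0.998\,|E_H|\,(N+M-1).$$
If $m_p>499\,m_e$, as in nature, then \eqref{F} also holds for spinless electrons and protons of any spin and statistics.
\end{theorem}

\begin{proof}
For fixed protons and spinless electrons we claim that
\begin{equation}\label{static}
T_e+V_C\geq-0.499\,(N+M-1).
\end{equation}
If $N=0$ or $M=0$, the left side is nonnegative. If $N\geq1$ and $M\geq3$, we apply Theorem~\ref{thm:static} and $0.33\,M\leq0.499\,(M-1)$. The other cases are those of Proposition~\ref{prop:small}.

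Since $m/m_e+m/m_p=1$, we can write
$$H_{N,M}=\frac m{m_e}\Big(\frac{T_e}m+V_C\Big)+\frac m{m_p}\Big(\frac{T_p}m+V_C\Big).$$
By \eqref{static} and scaling, the first bracket is at least $-0.499\,m\,(N+M-1)$. So is the second, by exchanging the two species. For the last statement we drop $T_p$. This gives \eqref{F} with $B=0.499\,m_e$, and $B<m/2$ when $m_p>499\,m_e$.
\end{proof}

\subsection{Ionization equilibrium}

Let $H^\Lambda_{N,M}$ be the Hamiltonian in a ball $\Lambda$, with Dirichlet boundary conditions. The pressure at inverse temperature $\beta$ is
$$p(\beta,\mu)=\lim_{|\Lambda|\to\infty}\frac1{\beta|\Lambda|}\log\sum_{N,M}\tr e^{-\beta(H^\Lambda_{N,M}-\mu(N+M))}.$$
Giving both species the same chemical potential is no restriction \cite{LL}. The function $p$ is convex in $\mu$. The density of each species is $\varrho=\frac12\partial_\mu p$, where either one-sided derivative may be used. The ideal densities of free charges and of atoms are
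$$z_f=\Big(\frac{\sqrt{m_em_p}}{2\pi\beta}\Big)^{3/2}e^{\beta\mu},\qquad z_H=\Big(\frac{m_e+m_p}{2\pi\beta}\Big)^{3/2}e^{\beta(2\mu-E_H)}.$$

We recall the theorem on the molecular limit \cite{CLY,MM}, in the form given in \cite{GS}. Suppose that $E(N,M)-\mu_0(N+M)\geq\sigma(N+M)$ for some $\sigma>0$ and all $N,M$. Let $\mathcal G$ be the set of pairs $(N,M)\neq(0,0)$ which minimize the left side. Suppose also that either all of them are neutral, or both signs of the charge occur. Then, as $\beta\to\infty$ and $\mu\to\mu_0$,
\begin{equation}\label{mol}
\beta p=(1+o(1))\inf_{\lambda\in\R}\sum_{(N,M)\in\mathcal G}g_{N,M}\Big(\frac{Nm_e+Mm_p}{2\pi\beta}\Big)^{3/2}e^{-\beta[E(N,M)-\mu(N+M)-\lambda(M-N)]}.
\end{equation}
Here $g_{N,M}$ is the multiplicity of the ground state once the center of mass is removed. Theorem~\ref{thm:F} allows us to identify $\mathcal G$.

\begin{corollary}[Atomic phase and Saha's law]\label{cor:saha}
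Let $\mu_0<0.998\,E_H$. As $\beta\to\infty$ and $\mu\to\mu_0$,
\begin{equation}\label{prho}
\beta p=(2z_f+z_H)(1+o(1)),\qquad\varrho=(z_f+z_H)(1+o(1)).
\end{equation}
Consequently $\beta p=(1+\alpha+o(1))\,\varrho$, where the degree of ionization $\alpha\in(0,1)$ is the solution of
$$\frac{\alpha^2}{1-\alpha}=\frac1\varrho\Big(\frac m{2\pi\beta}\Big)^{3/2}e^{-\beta|E_H|}.$$
The gas is fully ionized $(\alpha\to1)$ if $\mu_0<E_H$, and atomic $(\alpha\to0)$ if $E_H<\mu_0<0.998\,E_H$. Every limit of $\alpha$ in $(0,1)$ occurs for $\mu=E_H+\theta/\beta$ with a suitable $\theta\in\R$.
\end{corollary}

\begin{proof}
Put $\sigma=0.998\,E_H-\mu_0>0$. The quantity $E(N,M)-\mu_0(N+M)$ equals $|\mu_0|$ for a single particle and $|\mu_0|+E_H-\mu_0$ for the atom. For any other nonempty system it is at least $|\mu_0|+\sigma(N+M-1)$, by Theorem~\ref{thm:F}. In all cases it is at least $\sigma(N+M)$. Hence $\mathcal G=\{(1,0),(0,1)\}$ if $\mu_0<E_H$, $\mathcal G=\{(1,1)\}$ if $\mu_0>E_H$, and $\mathcal G$ is the union of these sets if $\mu_0=E_H$. In the first two cases the missing term of $2z_f+z_H$ is negligible, so \eqref{mol} gives the pressure.

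For the density, we bound $\partial_\mu p$ by the difference quotients between $\mu$ and $\mu\pm\delta/\beta$, and let $\beta\to\infty$ and then $\delta\to0$. Finally $z_f^2/z_H=(m/2\pi\beta)^{3/2}e^{-\beta|E_H|}$, so that $\alpha=z_f/(z_f+z_H)+o(1)$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:static} and Proposition~\ref{prop:small}}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:static}}

We take $q=1$ until Step 6. We write $r_j=|x-R_j|$ and
$$\Gamma_j=\{x:\ r_j\leq r_k\text{ for all }k\},\qquad D_j=\tfrac12\min_{k\neq j}|R_j-R_k|,$$
with $D_1=\infty$ if $M=1$. The cell $\Gamma_j$ contains the ball $B(R_j,D_j)$. Its complement contains a half-space at distance $D_j$ from $R_j$.

\paragraph*{Step 1. The kinetic energy.}
For $d>0$ and $r<d$, set $t=1-r/d$ and
\begin{equation}\label{nW}
n_d(r)=1+\frac43\,d\,t^2+\frac{16}{45}\,d^2t^4,\qquad W_d(r)=\frac1r-\frac{1.525}d-0.68\,t^2 .
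\end{equation}
For $r\geq d$, set $n_d=1$ and $W_d=0$.

\begin{lemma}\label{lem:kin}
Choose finite radii $0<d_j\leq D_j$, and let $n=n_{d_j}(r_j)$ and $W=W_{d_j}(r_j)$ on $\Gamma_j$. If $0\leq\gamma\leq1$ has finite trace and finite kinetic energy, then
$$\tfrac12\tr(-\Delta\gamma)\geq c\int\frac{\rho_\gamma^{5/3}}n+\int W\rho_\gamma .$$
\end{lemma}

\begin{proof}
The balls $B(R_j,d_j)$ are disjoint. In one of them, dropping the index $j$, let $\hat r$ be the radial unit vector and
$$z=\tfrac45\,d\,t^2,\qquad\chi=(1+z)^{-1/2},\qquad J=t\,\hat r .$$
Outside the balls let $\chi=1$. Take $\psi\in H^1(\R^3)$ and put $X=\nabla\psi+J\psi$ in the ball. Since $J$ vanishes on the boundary and $\operatorname{div}J=2/r-3/d$, integration by parts gives
\begin{equation}\label{ibp}
\int_{r<d}|\nabla\psi|^2=\int_{r<d}|X|^2+\int_{r<d}\Big(\frac2r-\frac3d-t^2\Big)|\psi|^2 .
\end{equation}
Next, $\nabla\chi=\frac45\chi J/(1+z)$, so that
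$$\nabla(\chi\psi)=\chi\Big(X-\frac{z+1/5}{1+z}\,J\psi\Big).$$
From $|a+b|^2\leq(1+z)(|a|^2+|b|^2/z)$ we get
$$|\nabla(\chi\psi)|^2\leq|X|^2+\frac5{4d}\Big(\frac{z+1/5}{1+z}\Big)^2|\psi|^2\leq|X|^2+\Big(\frac{0.05}d+0.36\,t^2\Big)|\psi|^2 .$$
The second inequality follows from $(1+9z)(1+z)^2-(1+5z)^2=z(1-3z)^2\geq0$. Together with \eqref{ibp}, this yields
$$\tfrac12\int_{\R^3}|\nabla\psi|^2\geq\tfrac12\int_{\R^3}|\nabla(\chi\psi)|^2+\int_{\R^3}W|\psi|^2 .$$
We sum over the spectral decomposition of $\gamma$ and apply (LT) to $\chi\gamma\chi$, which lies between $0$ and $1$ and has density $\chi^2\rho_\gamma$. It remains to note that $\chi^{-10/3}=(1+z)^{5/3}\leq1+\frac53z+\frac59z^2=n$.
\end{proof}

\paragraph*{Step 2. The electrostatic energy.}
We screen each proton by a radial potential. The reference one is
$$u(r)=1-\frac r2\quad(r\leq1),\qquad u(r)=\frac1{2r}\quad(r\geq1).$$
The radius $d_j$ and the screening potential $u_j$ depend on $D=D_j$ as follows.
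\begin{itemize}
\item If $D\leq2$, then $d_j=\min(D,1)$ and $u_j=u$.
\item If $D>2$, then $d_j=3/2$. With $\varepsilon=0.16/D$ and $t=1-2r/3$, we set
$$u_j(r)=\begin{cases}0.44+0.44\,t+0.28\,t^2-\varepsilon,&r\leq3/2,\\ 0.66/r-\varepsilon,&3/2\leq r\leq D,\\ u(r),&r\geq D.\end{cases}$$
\end{itemize}
Each $u_j$ is Lipschitz and equals $u$ on $[D_j,\infty)$. Let $\phi_j(r)=1/r-u_j(r)$, and let $\phi=\phi_j(r_j)$ on $\Gamma_j$. On $\Gamma_j\cap\Gamma_k$ we have $r_j=r_k\geq\max(D_j,D_k)$. Hence $\phi$ is continuous across the faces of the cells.

\begin{lemma}\label{lem:el}
For every $0\leq\rho\in L^1\cap L^{5/3}(\R^3)$,
$$\frac12D(\rho,\rho)-\int V\rho+U\geq-\int\phi\rho-\sum_j\Big(\frac12\int_0^\infty u_j'(r)^2r^2dr-G(D_j)\Big),$$
where $G(\infty)=0$ and
$$G(D)=\frac14\int_D^\infty\Big(1-\frac Dr\Big)\frac{(1+r^2u'(r))^2}{r^2}\,dr .$$
\end{lemma}

\begin{proof}
The function $\Phi=V-\phi$ is Lipschitz and tends to zero at infinity, with $\nabla\Phi=O(|x|^{-2})$. Completing a square gives
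\begin{equation}\label{dual}
\frac12D(\rho,\rho)\geq\int\Phi\rho-\frac1{8\pi}\int|\nabla\Phi|^2 .
\end{equation}
We write $|\nabla\Phi|^2=2\nabla V\cdot\nabla\Phi+|\nabla\phi|^2-|\nabla V|^2$ and use
$$\frac1{4\pi}\int\nabla V\cdot\nabla\Phi=\sum_j\Phi(R_j)=2U+\sum_ju_j(0),\qquad\frac1{8\pi}\int\Big(|\nabla V|^2-\sum_jr_j^{-4}\Big)=U,$$
$$\frac1{8\pi}\int_{\R^3}\big(\phi_j'(r_j)^2-r_j^{-4}\big)=-u_j(0)+\frac12\int_0^\infty u_j'^2r^2dr .$$
All these integrals converge absolutely. As $|\nabla\phi|^2=\phi_j'(r_j)^2$ on $\Gamma_j$, we find
$$\frac1{8\pi}\int|\nabla\Phi|^2=U+\sum_j\Big(\frac12\int_0^\infty u_j'^2r^2dr-\frac1{8\pi}\int_{\R^3\setminus\Gamma_j}\phi_j'(r_j)^2\Big).$$
A half-space at distance $D_j$ covers the fraction $(1-D_j/r)/2$ of the sphere of radius $r>D_j$. So the last integral, with its factor $1/8\pi$, is at least $G(D_j)$. We conclude by \eqref{dual}.
\end{proof}

\paragraph*{Step 3. A pointwise bound.}
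For $v\in\R$ and $n\geq1$, define
$$P(v,n)=\sup_{\rho\geq0}\Big\{(v+0.001)\rho+C\rho^{4/3}-\frac cn\,\rho^{5/3}\Big\}\geq0 .$$

\begin{lemma}\label{lem:P}
Let $w=v/n+1/6$ and $A(w)=\max\{0.066,\ 0.0623+0.0052\,w\}$. Then
$$P(v,n)\leq A(w)\,n^2\,(v+n/6)_+^2 .$$
\end{lemma}

\begin{proof}
With $\rho=n^3y^3$, the expression in braces is at most $n^4y^3(w-k(y))$, where
$$k(y)=0.1656-1.451\,y+4.141\,y^2>0 .$$
We must show that $\max_{y\geq0}y^3(w-k(y))\leq Aw_+^2$, with $A=A(w)$. We may assume that this maximum is positive. Then $w>0$, and a maximizer $y$ satisfies $w=k(y)+yk'(y)/3$. Since $y^3w\leq Aw^2+y^6/(4A)$, it suffices to check that $4A\,k(y)\geq y^3$ at this point.

If $y\leq1/2$, we use $4A\geq0.264$ and
$$0.264\,k(y)-y^3\geq(y-0.293)^2(0.507-y)\geq0 .$$
Indeed, the first two members differ by at least $10^{-4}(1.9-1.2\,y+2.2\,y^2)>0$.

If $y\geq1/2$, the equation for $w$ gives $4A\geq0.2526-0.0403\,y+0.1435\,y^2$. Multiplying out,
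$$4A\,k(y)-y^3\geq(0.77\,y^2-0.893\,y+0.215)^2+10^{-4}\big(13\,y^4-3\,y^2+107\,y-44\big)>0 .\qedhere$$
\end{proof}

\paragraph*{Step 4. Reduction to one proton.}
Consider a normalized antisymmetric state of finite kinetic energy, with density $\rho$. Its one-particle density matrix lies between $0$ and $1$. Lemma~\ref{lem:kin}, (LO) and Lemma~\ref{lem:el} give
\begin{multline*}
\langle T_e+V_C\rangle+0.499\,N\geq\int\Big(\frac cn\rho^{5/3}-C\rho^{4/3}-(\phi-W-0.499)\rho\Big)\\
-\sum_j\Big(\frac12\int_0^\infty u_j'^2r^2dr-G(D_j)\Big).
\end{multline*}
Put $v_j=\phi_j-W_{d_j}-1/2$. On $\Gamma_j$, the first integrand is at least $-P(v_j,n_{d_j})$. Since $P\geq0$, we may extend the integral of this function to $\R^3$. Therefore
\begin{equation}\label{red}
T_e+V_C\geq-0.499\,N-\sum_jb(D_j),
\end{equation}
where
$$b(D_j)=\frac12\int_0^\infty u_j'^2r^2dr+4\pi\int_0^\infty P(v_j,n_{d_j})\,r^2dr-G(D_j).$$

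\paragraph*{Step 5. Proof that $b(D)\leq0.33$ for all $D\in(0,\infty]$.}
We drop the indices and write $s=r/d=1-t$ in the ball $r<d$. In view of Lemma~\ref{lem:P}, we have to estimate
$$S=\int_0^\infty n^2(v+n/6)_+^2\,r^2dr .$$
All integrals over the ball are computed from
\begin{equation}\label{beta}
\int_0^1s^i\,t^l\,ds=\frac{i!\;l!}{(i+l+1)!}.
\end{equation}
We also note that $\frac12\int_0^\infty u'^2r^2dr=1/6$, and that $G(D)=1/(32D)$ for $D\geq1$.

\medskip\noindent\emph{Case $D\leq1$.} Here $d=D$. In the ball,
$$v=\frac{1.525}d-\frac32+\frac{d\,s}2+0.68\,t^2\leq v_0+0.68\,t^2,\qquad v_0:=\frac{1.525}d-\frac32+\frac d2\geq\frac{0.525}d .$$
As $n\geq1+\frac43dt^2$, this implies $v\leq v_0n$, and so $w\leq1.525/d-5/6$. The same bound holds for $r\geq d$, where $w=1/r-u(r)-1/3$ is decreasing. With $\delta=1-d$, we obtain
\begin{equation}\label{A}
4\pi A(w)\leq4\pi\Big(0.058+\frac{0.008}d\Big)\leq\frac{0.8294-0.7288\,\delta}d .
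\end{equation}
Next,
\begin{equation}\label{S}
S=d\int_0^1F^2s^2ds+\int_d^1\Big(1-\frac43r+\frac12r^2\Big)^2dr+\frac1{216},
\end{equation}
where the last term comes from $1\leq r\leq3/2$, and $F=d\,n\,(v+n/6)$ is the polynomial
\begin{align*}
F={}&\frac{61}{40}+d\Big(-\frac43+\frac{407}{150}t^2\Big)+d^2\Big(\frac s2-\frac{14}9t^2+\frac{326}{225}t^4\Big)\\
&+d^3\Big(\frac23st^2-\frac{16}{135}t^4+\frac{272}{1125}t^6\Big)+d^4\Big(\frac8{45}st^4+\frac{64}{405}t^6\Big)+\frac{128}{6075}\,d^5t^8 .
\end{align*}
By \eqref{beta}, $\int_0^1F^2s^2ds$ is a polynomial of degree ten in $d$. Rounded to five decimals, its first five coefficients are
$$0.77521,\qquad-1.07970,\qquad0.68671,\qquad-0.20246,\qquad0.02634 .$$
The other six are positive, with a sum less than $0.00145$. The last two terms of \eqref{S} add up to
$$\frac{113}{360}-d+\frac43d^2-\frac{25}{27}d^3+\frac13d^4-\frac1{20}d^5 .$$
It follows that
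\begin{align}
S&\leq0.3139-0.2247\,d+0.2537\,d^2-0.2392\,d^3+0.1309\,d^4-0.0222\,d^5\notag\\
&=0.2124+0.0223\,\delta+0.0995\,\delta^2-0.0624\,\delta^3+0.0199\,\delta^4+0.0222\,\delta^5\notag\\
&\leq0.2124+0.0223\,\delta+0.1\,\delta^2 .\label{Sbound}
\end{align}
The repulsive term is explicit:
$$d\,G(d)=\frac18-\frac5{12}d+\frac5{16}d^2-\frac14d^2\log d+\frac1{96}d^4 .$$
At $d=1$ this function equals $1/32$ and its first two derivatives vanish. Its third derivative is $d/4-1/(2d)\leq-1/4$ on $(0,1]$. Hence $d\,G(d)\geq1/32+\delta^3/24$. Combining this with \eqref{A} and \eqref{Sbound}, we get
\begin{align*}
d\,\big(0.33-b(D)\big)&\geq\Big(0.33-\frac16\Big)(1-\delta)+\frac1{32}+\frac{\delta^3}{24}\\
&\qquad-(0.8294-0.7288\,\delta)(0.2124+0.0223\,\delta+0.1\,\delta^2)\\
&\geq0.0184-0.0271\,\delta-0.0667\,\delta^2+0.1145\,\delta^3 .
\end{align*}
On $[0,1]$ this cubic is smallest at $\delta=0.5356\ldots$, where it exceeds $0.002$.

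\medskip\noindent\emph{Case $1<D\leq2$.} Now $d=1$, and \eqref{A} and \eqref{Sbound} apply with $\delta=0$. Thus
$$b(D)\leq\frac16+0.8294\times0.2124-\frac1{64}<0.3273 .$$

\noindent\emph{Case $D>2$.} Now $d=3/2$ and $0\leq\varepsilon<0.08$. For $r\geq3/2$ we have $\phi\leq0.34/1.5+0.08<1/3$, so $w<0$ and $P=0$. In the ball,
$$n=1+2t^2+\frac45t^4,\qquad v+\frac n6=\frac{73}{300}+\varepsilon-\frac{11}{25}t+\frac{11}{15}t^2+\frac2{15}t^4\leq\frac n3 .$$
Hence $A(w)=0.066$. From \eqref{beta} we find
$$S\leq0.1072+0.8394\,\varepsilon+1.803\,\varepsilon^2,\qquad\frac12\int_0^\infty u_j'^2r^2dr=0.23224-0.58\,\varepsilon .$$
Since $G(D)\geq0.195\,\varepsilon$, we conclude that
$$b(D)\leq0.3212-0.078\,\varepsilon+1.5\,\varepsilon^2<0.325 .$$
By \eqref{red}, the theorem is proved for $q=1$.

\paragraph*{Step 6. Several spin states.}
Let $K=c\int\rho^{5/3}/n$. With $q$ spin states, the proof of Lemma~\ref{lem:kin} gives $\langle T_e\rangle\geq q^{-2/3}K+\int W\rho$, while (LT) gives $\langle T_e\rangle\geq q^{-2/3}K$. We average these bounds with the weights $q^{-2/3}$ and $1-q^{-2/3}$, and obtain $q^{2/3}\langle T_e\rangle\geq K+\int W\rho$. Steps 2 to 5 then show that
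$$q^{2/3}T_e+V_C\geq-0.499\,N-0.33\,M$$
for all positions of the protons. A dilation by the factor $q^{2/3}$ completes the proof.\qed

\subsection{Proof of Proposition~\ref{prop:small}}

Throughout this proof we discard the repulsion between the electrons. If $M=1$ and $N\geq2$, the spectrum of hydrogen gives the lower bound $-1/2-(N-1)/8\geq-0.499\,N$.

Let $M=2$, $R=|R_1-R_2|$ and $h=-\frac12\Delta-1/r_1-1/r_2$. The operator $h$ commutes with the reflection which exchanges the protons.

\begin{lemma}\label{lem:two}
For all $R>0$ we have $h\geq-0.705-1/R$. On odd functions, $h\geq-25/32$.
\end{lemma}

\begin{proof}
We construct positive supersolutions in the coordinates $\xi=(r_1+r_2)/R\geq1$ and $\eta=(r_1-r_2)/R\in[-1,1]$. Let $\kappa>0$ and $\omega=\kappa R/2$. On functions of $\xi$ and $\eta$,
$$\tfrac12R^2(\xi^2-\eta^2)\big(h+\tfrac12\kappa^2\big)=L_\xi+L_\eta,$$
where
$$L_\xi=-\partial_\xi(\xi^2-1)\partial_\xi+\omega^2(\xi^2-1)-2R\xi,\qquad L_\eta=-\partial_\eta(1-\eta^2)\partial_\eta+\omega^2(1-\eta^2).$$
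Take $X=e^{-\omega\xi}(1+\xi)^\sigma$ with $\sigma=2/\kappa-1$, the leading factor in Jaff\'e's expansion \cite{Ja}. Then
$$\frac{L_\xi X}X=-\sigma-2\omega\sigma-\sigma^2\,\frac{\xi-1}{\xi+1}\geq-(2-\kappa)\Big(R+\frac2{\kappa^2}\Big).$$
For $\ell\in\{0,1\}$, take $Y=\eta^\ell e^{\nu\eta^2/2}$, where $\nu>0$ solves $\nu^2+(3+2\ell)\nu=\omega^2$. Then
$$\frac{L_\eta Y}Y=2\ell+2\nu+\nu^2(1-\eta^2)^2\geq\sqrt{(3+2\ell)^2+\kappa^2R^2}-3 .$$
The function $XY$ is smooth away from the protons. It is positive on $\R^3$ if $\ell=0$, and on the half-space $\{\eta>0\}$ if $\ell=1$. Suppose that
\begin{equation}\label{crit}
\sqrt{(3+2\ell)^2+\kappa^2R^2}\geq3+(2-\kappa)\Big(R+\frac2{\kappa^2}\Big).
\end{equation}
The ground state substitution then gives $h\geq-\kappa^2/2$, on all functions if $\ell=0$ and on odd functions if $\ell=1$.

For $\ell=1$ we choose $\kappa=5/4$. The right side of \eqref{crit} is $3.96+\frac34R$. By the Cauchy-Schwarz inequality, the left side is at least $4+\frac35\kappa R=4+\frac34R$.

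For $\ell=0$ we choose $\kappa^2=1.41+2/R$. If $\kappa\geq2$, then \eqref{crit} is obvious. Otherwise $\kappa=3/2+\tau$ with $|\tau|\leq1/2$. We bound the left side of \eqref{crit} from below by $1.8+0.8\,\kappa R$ and substitute $R=2/(\kappa^2-1.41)$. It then suffices to observe that
\begin{align*}
\kappa^2(1.8\,\kappa-2)-(\kappa^2-1.41)(0.6\,\kappa^2-\kappa+2)&=0.021-0.072\,\tau+\tau^2(1.346-0.8\,\tau-0.6\,\tau^2)\\
&\geq0.021-0.072\,\tau+0.796\,\tau^2>0 .\qedhere
\end{align*}
\end{proof}

We now write $h=\frac12(h_1+h_2)$, where $h_j=-\frac12\Delta-2/r_j$ has the eigenvalues $-2/i^2$ with multiplicities $i^2$. On the orthogonal complement of the ground states of $h_1$ and $h_2$ we have $h\geq-1/2$. These two states span one even and one odd function. So $h$ has at most one even and one odd eigenvalue below $-1/2$.

For $N=1$, Lemma~\ref{lem:two} gives $T_e+V_C\geq-0.705$, which is enough. For $2\leq N\leq12$, Lemma~\ref{lem:two} and the Pauli principle give
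$$T_e+V_C\geq-0.705-\frac{25}{32}-\frac{N-2}2=-\frac{N+1}2+0.01375\geq-0.499\,(N+1).$$
For $N\geq13$ we fill the levels of $h_1$ and $h_2$ separately, which gives
$$T_e+V_C\geq-4-\frac29\,(N-5)\geq-0.499\,(N+1).$$
The proposition follows.\qed

\subsection*{Concluding remarks}

The restriction to one electronic spin state is essential to our numbers. With two spin states, Theorem~\ref{thm:static} bounds the energy of neutral hydrogen with fixed protons by $-1.32$ per atom, while \eqref{F} asks for a bound above $-1$. We have not closed this gap. A large part of the loss comes from (LO), which ignores the kinetic energy needed to correlate the electrons.

Even without spin there is little room in the proof, since $b(D)$ has to stay below $1/3$. The constant $0.998$ in Theorem~\ref{thm:F} is not expected to be optimal, and any improvement would enlarge the interval of chemical potentials on which Corollary~\ref{cor:saha} gives an atomic gas. Finally, that corollary concerns a limit in which the temperature and the density both vanish. Describing atoms at fixed positive temperature and density is a separate open problem \cite{Le}.

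\end{document}
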